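\documentclass[11pt]{article}
\usepackage{a4wide}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}{Problem}

\newcommand{\Tw}{T_\mathrm{w}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ch}{\mathcal{C}}
\newcommand{\A}{\mathcal{A}}

\begin{document}

\title{Tight enumeration of simple topological graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A drawing of a graph in the plane is {\em simple\/} if any two edges meet at most once, either at a common endpoint or at a crossing. Two drawings of a graph are {\em weakly isomorphic\/} if the same pairs of edges cross in both.

We prove that every graph with $n$ vertices and $m$ edges has at most $2^{O(m^{2/3}n^{2/3})}$ simple drawings up to weak isomorphism. This improves the bounds $2^{O(n^2\log(m/n))}$ and $2^{O(mn^{1/2}\log n)}$ of Kyn\v cl, and the exponent is optimal up to a constant factor in the whole range $n/2\le m\le\binom n2$. In particular, the complete graph $K_n$ has $2^{\Theta(n^2)}$ weakly nonisomorphic simple drawings, where the previous upper bound was $2^{n^2\alpha(n)^{O(1)}}$. It also follows that there are $2^{\Theta(n^{4/3})}$ intersection graphs of $n$ pseudosegments. Here the previous upper bounds were $2^{O(n^{3/2}\log n)}$ in general and $2^{O(n^{4/3}\log^2 n)}$, due to Fox, Pach and Suk, for $x$-monotone pseudosegments.
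\end{abstract}


\section{Introduction}

A {\em topological graph\/} is a graph drawn in the plane, with distinct points as vertices and simple curves as edges. We require that no edge contains a vertex in its interior, that two edges cross properly wherever their interiors meet, and that no point is a crossing of three edges. A topological graph is {\em simple\/} if no two edges share more than one point, endpoints included. We may assume that all curves are piecewise linear.

All graphs are labeled. Two drawings of a graph $G$ are {\em weakly isomorphic\/} if the same pairs of edges cross in both. We write $\Tw(G)$ for the number of weak isomorphism classes of simple drawings of $G$. Pach and T\'oth~\cite{PT06} showed that $2^{\Omega(n^2)}\le\Tw(K_n)\le 2^{O(n^2\log n)}$. The best upper bounds known to us are due to Kyn\v cl~\cite{K13}.

\begin{theorem}\label{thm_old}{\rm\cite{K13}}
A graph $G$ with $n$ vertices and $m$ edges satisfies $\Tw(G)\le 2^{O(n^2\log(m/n))}$, and also $\Tw(G)\le 2^{O(mn^{1/2}\log n)}$ when $m<n^{3/2}$. Moreover, $\Tw(K_n)\le 2^{n^2\alpha(n)^{O(1)}}$, where $\alpha$ is the inverse Ackermann function.
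\end{theorem}

We replace all three estimates by a single bound, which is tight.

\begin{theorem}\label{thm_main}
Every graph $G$ with $n$ vertices and $m$ edges satisfies
$$\Tw(G)\le 2^{O(m^{2/3}n^{2/3})}.$$
Conversely, if $n$ is sufficiently large and $n/2\le m\le\binom n2$, then some graph $G$ with at most $n$ vertices and at most $m$ edges satisfies
$$\Tw(G)\ge 2^{\Omega(m^{2/3}n^{2/3})}.$$
\end{theorem}

Our contribution is the upper bound, proved in Section~\ref{sec_upper}. The lower bound, proved in Section~\ref{sec_lower}, is a routine variation of constructions from~\cite{FPS24,PT06}.

For complete graphs, Theorem~\ref{thm_main} matches the lower bound of Pach and T\'oth.

\begin{corollary}\label{cor_complete}
We have $\Tw(K_n)=2^{\Theta(n^2)}$.
\end{corollary}

More generally, $\Tw(G)=2^{\Theta(n^2)}$ for every graph with $\Omega(n^2)$ edges, such as $K_{n,n}$, since the lower bound $2^{\Omega(m)}$ from~\cite{K13} applies to these graphs.

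A family of {\em pseudosegments\/} is a family of simple curves in which any two members are disjoint or meet in a single proper crossing. Kyn\v cl~\cite{K13} deduced from Theorem~\ref{thm_old} that $n$ pseudosegments have at most $2^{O(n^{3/2}\log n)}$ different intersection graphs. Fox, Pach and Suk~\cite{FPS24} constructed $2^{\Omega(n^{4/3})}$ such graphs, and proved the upper bound $2^{O(n^{4/3}\log^2n)}$ under the additional assumption that the curves are $x$-monotone. Applying Theorem~\ref{thm_main} to a matching removes both the assumption and the logarithms.

\begin{corollary}\label{cor_pseudo}
The number of intersection graphs of $n$ pseudosegments is $2^{\Theta(n^{4/3})}$.
\end{corollary}

To prove the upper bound, we cut the drawing recursively into boxes and describe the pieces of the edges up to homotopy. Pieces with no end at a vertex behave like pseudolines. They leave the recursion and are counted by a purely combinatorial result, Theorem~\ref{thm_ss} in Section~\ref{sec_ss}. This outline follows the recursion on vertical strips in~\cite{FPS24}, with planar separators in place of vertical lines. The main difficulty is to say how the pieces in two neighboring boxes fit together without spending $\log n$ bits on every piece. As in~\cite{K13}, we treat the edges incident with one vertex together. Their pieces do not cross, and we show that only few noncrossing families can be chosen from the pieces already described. This is an analogue of the theorem of Ajtai, Chv\'atal, Newborn and Szemer\'edi~\cite{ACNS82} that a drawing of $K_n$ has only $2^{O(n)}$ crossing-free subgraphs.

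Logarithms have base $2$, all implied constants are absolute, and $[k]=\{1,2,\dots,k\}$.


\section{Preliminaries}

\subsection{Elementary estimates}

For $d>0$ and $k\ge0$ let
$$\varphi(d,k)=d\log(2+k/d),$$
and let $\varphi(0,k)=0$. A $k$-element set has $2^{O(\varphi(d,k))}$ subsets of size at most $d$. The function $\varphi$ is nondecreasing in both variables, concave, and homogeneous of degree $1$. Hence
\begin{equation}\label{eq_sum}
\sum_i\varphi(d_i,k_i)\le\varphi\Bigl(\sum_i d_i,\sum_i k_i\Bigr).
\end{equation}
We also use, without further mention, that there are at most $2^{s+t}$ sequences of $s$ nonnegative integers with sum at most $t$.

\subsection{Counting independent sets}

Let $P$ be a finite set and let $K$ be a graph whose vertices are some ordered pairs of distinct elements of $P$. We call $K$ {\em crossing-like\/} if for all disjoint $U,W\subseteq P$, every set of more than $10(|U|+|W|)$ vertices of $K$ contained in $U\times W$ includes two adjacent pairs with no element in common.

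The following lemma is an abstract version of the result from~\cite{ACNS82}. The proof combines the probabilistic proof of the crossing lemma with the method of Kleitman and Winston~\cite{KW82}.

\begin{lemma}\label{lem_indep}
If $|P|=k$ and $K$ is crossing-like, then $K$ has at most $2^{O(\varphi(d,k))}$ independent sets of size at most $d$.
\end{lemma}

\begin{proof}
We may delete all edges of $K$ joining pairs with a common element. Let $J$ be a set of $N\ge80k$ vertices of $K$ inducing $X$ edges. Let $p=40k/N$, and put every element of $P$ independently into $U$, into $W$, or into neither, with probabilities $p$, $p$ and $1-2p$. If we remove one end of every edge induced by $J\cap(U\times W)$, then at most $10(|U|+|W|)$ pairs remain in this set. Taking expectations gives
$$p^2N-p^4X\le20pk=p^2N/2.$$
So some vertex of $J$ has at least $2X/N\ge(N/40k)^2$ neighbors in $J$.

We first bound the number of all independent sets $I$. Start with $J=V(K)$. While $|J|>2^7k$, take a vertex $x$ of maximum degree in $K[J]$, breaking ties by a fixed order, and ask whether $x\in I$. Remove $x$ from $J$, and if the answer is positive, remove its neighbors too. The set $I$ is determined by the answers and by its intersection with the final set $J$.

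Let $i\ge7$ and consider the questions asked while $2^ik<|J|\le2^{i+1}k$. They occur only if $2^i\le k$, and there are at most $2^ik$ of them. Every positive answer removes at least $4^i/1600$ vertices, so at most $1+1600k/2^i=O(k/2^i)$ of the answers are positive. Their positions can be chosen in $2^{O(ik/2^i)}$ ways. Since $\sum_i i/2^i$ converges, $K$ has $2^{O(k)}$ independent sets.

This proves the lemma when $2d\ge k$. Otherwise, the pairs of an independent set of size at most $d$ lie within a $2d$-element subset of $P$, and the subgraph of $K$ on the pairs within this subset is again crossing-like. This gives the bound $\binom k{2d}2^{O(d)}$.
\end{proof}


\section{Strongly separated families}\label{sec_ss}

Two subsets $A,A'$ of a linearly ordered set are {\em strongly separated\/} if all elements of $A\setminus A'$ precede all elements of $A'\setminus A$, or vice versa. A family $\F$ is {\em strongly separated\/} if any two of its members are. Such families, also called ABA-free hypergraphs, describe the positions of points relative to pseudolines~\cite{KP14}. The {\em trace\/} of $\F$ on a set $Q$ is the family $\F_Q=\{A\cap Q;\,A\in\F\}$. A trace of a strongly separated family is strongly separated. The goal of this section is the following theorem.

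\begin{theorem}\label{thm_ss}
For $M\ge k$, there are at most $2^{O(M^{2/3}k^{2/3})}$ strongly separated families of at most $M$ subsets of $[k]$.
\end{theorem}

For $M=k$, a bound of this kind with an extra factor $\log^2k$ in the exponent follows from~\cite{FPS24}. The theorem can be seen as an enumerative counterpart of the $O(n^{4/3})$ algorithm of Chan and Zheng~\cite{CZ21} for Hopcroft's problem. As they do, we avoid logarithmic factors by reusing information along a hierarchical partition of the points.

\subsection{Wiring diagrams}

A {\em wiring diagram\/} consists of $k$ graphs of continuous functions on $\mathbb R$, called {\em wires}, such that any two meet exactly once, at a crossing, and no three have a common point. The wires are labeled $1,\dots,k$ from bottom to top on the far left. The {\em chamber set\/} of a face of the diagram is the set of wires passing below the face.

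\begin{theorem}\label{thm_LZ}{\rm\cite[Theorem 1.6]{LZ98}}
The inclusion-maximal strongly separated families of subsets of $[k]$ are exactly the families of all chamber sets of wiring diagrams with $k$ wires.
\end{theorem}

There are $2^{O(k^2)}$ combinatorially different wiring diagrams~\cite{F97,Kn92}, each with $O(k^2)$ faces. Hence there are $2^{O(k^2)}$ strongly separated families on $[k]$ in total.

A family of sets is {\em laminar\/} if any two of its members are nested or disjoint. The drawing used in the next proof goes back to Tamaki and Tokuyama~\cite{TT03} and to Sharir and Smorodinsky~\cite{SS03}.

\begin{lemma}\label{lem_laminar}
A strongly separated family on $[k]$ has at most $2^{O(\varphi(d,k))}$ laminar subfamilies of size at most $d$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm_LZ}, we may assume that the family consists of all chamber sets of a wiring diagram. For $a<b$, let $S_{ab}$ be the set of wires passing below the crossing of $a$ and $b$. The four faces around this crossing have the chamber sets $S$ with $S_{ab}\subseteq S\subseteq S_{ab}\cup\{a,b\}$. The face on the left has the chamber set $A_{ab}=S_{ab}\cup\{a\}$. All chamber sets are of the form $A_{ab}$, except for those of the $k+1$ faces unbounded to the right. Let $K$ be the graph on the pairs $(a,b)$, $a<b$, in which $(a,b)$ and $(a',b')$ are adjacent if $A_{ab}$ and $A_{a'b'}$ are neither nested nor disjoint. By Lemma~\ref{lem_indep}, it suffices to show that $K$ is crossing-like.

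Place every $p\in[k]$ at the point $(p,0)$. Draw every pair $a<b$ as an $x$-monotone edge $ab$ that passes above an intermediate point $p$ if $p\in S_{ab}$, and below it otherwise. A graph with $q$ vertices and more than $3q$ edges is not planar, so by the Hanani--Tutte theorem~\cite{T70} every drawing of it has two independent edges that cross an odd number of times. Let $ab$ and $a'b'$ be two such edges. We show that the two pairs are adjacent in $K$.

Let $x=\max(a,a')$ and $y=\min(b,b')$. Then $x<y$, and by symmetry we may assume that $ab$ is above $a'b'$ at the coordinate $x$ and below it at $y$. Choose a chamber set $S$ around the crossing of $a,b$ and a chamber set $S'$ around the crossing of $a',b'$ so that each of $a,b,a',b'$ lies in exactly one of $S,S'$. If $x=a'$, then $a'\in S_{ab}$, and if $x=a$, then $a\notin S_{a'b'}$. In both cases $x\in S\setminus S'$. Similarly $y\in S'\setminus S$. Since $S$ and $S'$ are strongly separated, it follows that $a,a'\in S\setminus S'$ and $b,b'\in S'\setminus S$. Therefore
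$$a'\in A_{ab}\cap A_{a'b'},\qquad a\in A_{ab}\setminus A_{a'b'},\qquad b\in A_{a'b'}\setminus A_{ab},$$
and the two pairs are adjacent.
\end{proof}

\subsection{Recovering a family from its traces}

\begin{lemma}\label{lem_merge}
Let $[k]$ be partitioned into at most eight sets. There are at most $2^{O(\varphi(M,k^2)+k)}$ strongly separated families of at most $M$ subsets of $[k]$ with prescribed traces on these sets.
\end{lemma}

\begin{proof}
Let $\F$ be such a family, and represent its members by faces of a wiring diagram. Record whether $\emptyset\in\F$, and assign every other member to a wire on the lower boundary of its face. Let $d_v$ be the number of members assigned to the wire $v$. These numbers can be chosen in at most $2^{M+k}$ ways.

Follow the wire $v$ from left to right. The chamber set directly above it loses $u$ at the crossing with a wire $u<v$, and gains $u$ at the crossing with a wire $u>v$. List the members assigned to $v$ in this order, and let $Q$ be a part of the partition. Their intersections with $\{u\in Q;\,u\le v\}$ form a nonincreasing sequence of sets, and their intersections with $\{u\in Q;\,u>v\}$ form a nondecreasing one. The distinct terms of each sequence form a chain in a known strongly separated family, namely a trace of $\F_Q$. By Lemma~\ref{lem_laminar}, the chain and the multiplicities of its terms can be chosen in $2^{O(\varphi(d_v,k))}$ ways. These at most sixteen sequences determine the members assigned to $v$. The lemma now follows from~\eqref{eq_sum}.
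\end{proof}

\subsection{A hierarchy of partitions}

The next lemma plays the role of a hierarchical cutting. It is built from the levels of an arrangement, in the spirit of Matou\v sek's construction~\cite{M90}.

\begin{lemma}\label{lem_hierarchy}
Let $\F$ be a strongly separated family of at most $M$ subsets of $[k]$ and let $2^s\le M$. There are partitions $\Pi_0=\{[k]\},\Pi_1,\dots,\Pi_s$ of $[k]$ such that
\begin{enumerate}
\item[(a)] every part of $\Pi_{i-1}$ is a union of at most eight parts of $\Pi_i$,
\item[(b)] every part of $\Pi_i$ has at most $\lceil k/4^i\rceil$ elements, and
\item[(c)] $\sum_{Q\in\Pi_i}|\F_Q|=O(2^iM)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $p\in[k]$, order $\F$ lexicographically as follows: $A$ precedes $A'$ if the first element of $A\triangle A'$ in the sequence $p,p-1,\dots,1,p+1,\dots,k$ belongs to $A$. Let $r_A(p)\in[M]$ be the position of $A$ in this order, and let $\lambda(p)$ be the number of members containing $p$. Then
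$$p\in A\iff r_A(p)\le\lambda(p).$$
As $p$ grows, the element deciding the order of $A$ and $A'$ does not decrease. By strong separation, $A$ and $A'$ change their order at most once. So the function $r_A$, interpolated linearly between the integers, has total variation less than $M$.

At stage $i$, let $h=2M/2^i$ and call the intervals $[jh,(j+1)h)$, $j\in\mathbb Z$, {\em bands}. To obtain $\Pi_i$, split every part of $\Pi_{i-1}$ into at most two sets according to the band containing $\lambda(p)$. Then cut each of these sets into consecutive blocks of size $\lceil k/4^i\rceil$, where the last block may be smaller. This gives (a) and (b). Every part $Q\in\Pi_i$ is associated with one band, and the parts associated with the same band span disjoint intervals $[\min Q,\max Q]$. Since $|\Pi_i|\le2|\Pi_{i-1}|+4^i$, we have $|\Pi_i|\le2\cdot4^i$.

We say that $A$ {\em splits\/} $Q$ if $\emptyset\ne A\cap Q\ne Q$. Let $Q\in\Pi_i$ have the band $[a,a+h)$. At most $3h+1$ members $A$ satisfy $a-h\le r_A(\min Q)\le a+2h$. Suppose that some other member $A$ splits $Q$. Then $r_A$ takes on $Q$ a value larger than $a$ and a value smaller than $a+h$. So over the interval $[\min Q,\max Q]$, the function $r_A$ runs through one of the two bands adjacent to $[a,a+h)$. Charge this portion of the graph of $r_A$, of variation at least $h$, to $Q$. Every portion is charged at most twice, once from the band above and once from the band below. Thus every member is charged by at most $2M/h=2^i$ parts. Allowing for the two sets $\emptyset$ and $Q$ in each trace, we get
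$$\sum_{Q\in\Pi_i}|\F_Q|\le2\cdot4^i(3h+3)+2^iM.$$
As $h\ge2$, this proves (c).
\end{proof}

\subsection{Proof of Theorem~\ref{thm_ss}}

If $M>k^2$, the bound $2^{O(k^2)}$ suffices. Otherwise let $s\ge0$ be the largest integer with $8^s\le k^2/M$. Then $8^s\le k\le M$, and both $2^sM$ and $k^2/4^s$ are $\Theta(M^{2/3}k^{2/3})$.

To describe $\F$, we first give the partitions from Lemma~\ref{lem_hierarchy}. By (a) there are at most $8^{ks}=2^{O(2^sM)}$ choices. By (c) there are $2^{O(2^sM)}$ choices for the sizes of the traces of $\F$ on all their parts. By (b),
$$\sum_{Q\in\Pi_i}|Q|^2\le2k^2/4^i.$$
Hence the traces on the parts of $\Pi_s$ can be chosen in $2^{O(k^2/4^s)}$ ways. Suppose that the traces on the parts of $\Pi_{i+1}$ are known. By Lemma~\ref{lem_merge} and~\eqref{eq_sum}, the logarithm of the number of choices for the traces on the parts of $\Pi_i$ is
$$O\bigl(\varphi(2^iM,k^2/4^i)+k\bigr)=O\bigl(2^iM(s-i+1)\bigr).$$
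The sum of these terms over $0\le i<s$ is $O(2^sM)$, and the trace on the only part of $\Pi_0$ is $\F$ itself. \qed


\section{The upper bound in Theorem~\ref{thm_main}}\label{sec_upper}

Isolated vertices do not affect $\Tw(G)$, so we assume that $G$ has none. In particular, $m\ge n/2$.

\subsection{Boxes and arcs}

A {\em box\/} is a closed topological disc $B$ with a nonempty finite set of {\em marked points\/} in its interior, and with the boundary divided into four consecutive sides: the {\em bottom}, the {\em right wall}, the {\em top\/} and the {\em left wall}. An {\em arc\/} is a simple curve in $B$ whose interior avoids the boundary and the marked points, and each of whose ends is a marked point or an interior point of a wall. An arc with two, one or no marked ends is a {\em link}, a {\em ray\/} or a {\em chord}, respectively. The marked end of a ray is its {\em source}. A family of arcs is {\em simple\/} if it forms a simple topological graph and no two arcs share an end on a wall. It is {\em noncrossing\/} if its arcs meet only at marked points.

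Two arcs are {\em homotopic\/} if one can be deformed into the other so that the interior avoids the marked points, the marked ends stay fixed, and the other ends slide along their walls. We write $[\Gamma]$ for the set of homotopy classes of the arcs in a family $\Gamma$. A set of classes is {\em compatible\/} if any two of them have noncrossing representatives. A chord is {\em trivial\/} if it can be deformed into a wall. All other arcs are {\em nontrivial}. We need three standard facts; see~\cite[Section 1.2]{FM12} for background.

\begin{proposition}\label{prop_top}
The following holds in every box.
\begin{enumerate}
\item[(a)] Finitely many classes of rays can be represented simultaneously by rays with finitely many crossings, so that two rays cross only if their classes are not compatible.
\item[(b)] Let $\gamma,\gamma'$ be nontrivial oriented arcs starting on the same wall, which are either noncrossing or the two orientations of one chord. If their oriented homotopy classes differ, then these classes determine which of $\gamma,\gamma'$ starts higher.
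\item[(c)] The parity of the number of crossings of two links with four distinct ends depends only on their classes.
\end{enumerate}
\end{proposition}

For (a), take geodesics in a hyperbolic metric in which the marked points are cusps and the walls are ideal vertices of the boundary. For (b), lift $\gamma$ and $\gamma'$ to the universal cover of the box with the marked points removed, starting on the same lift of the wall. The lifts are disjoint. They end at two further, distinct lifts of walls or marked points, which depend only on the classes, and the order of these around the cover gives the order of the starting points. Part (c) holds because neither link passes over an end of the other during a homotopy.

A {\em scaffold\/} for a family of arcs in $B$ is a connected plane graph drawn in $B$ that contains the boundary of $B$ and all the arcs, and has the marked points among its vertices. Scaffolds will serve to bound the complexity of auxiliary curves.

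\subsection{A construction of a hierarchy of boxes}\label{sub_construction}

A {\em divider\/} of a box is a simple curve through its interior from the bottom to the top that avoids the marked points and has some of them on each side. It cuts the box into two boxes and is a wall of both. We find good dividers by the fundamental cycle method of Lipton and Tarjan~\cite{LT79}, using the following result of Kyn\v cl, Pach, Radoi\v ci\'c and T\'oth.

\begin{theorem}\label{thm_KPRT}{\rm\cite[Theorem 2(ii)]{KPRT15}}
Any two nonadjacent vertices of a simple topological graph can be joined by a curve that has at most two points in common with each edge.
\end{theorem}

\begin{lemma}\label{lem_divider}
Let $B$ be a box with $k\ge2$ marked points, let $\Gamma$ be a simple family of arcs in $B$ and let $H$ be a scaffold for $\Gamma$. There is a divider with at most $3k/4$ marked points on each side that avoids the vertices of $H$, crosses every edge of $H$ only $O(1)$ times, and has $O(|\Gamma|)$ crossings with $\Gamma$ in total.
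\end{lemma}

\begin{proof}
Contract the boundary of $B$ to a single vertex, so that $H$ becomes a connected graph $H'$ on the sphere. Give an edge of the dual graph length $1$ if it crosses an arc of $\Gamma$, and length $0$ otherwise. Let $T^*$ be a shortest path tree of the dual graph, rooted at a face adjacent to the bottom. Every path in $T^*$ has length $O(|\Gamma|)$. Indeed, by Theorem~\ref{thm_KPRT}, applied to $\Gamma$ with two added isolated vertices, we can reach the boundary of $B$ from any face with at most $2|\Gamma|$ crossings. We can then walk along the boundary to the root with at most $2|\Gamma|$ more.

The edges of $H'$ not crossed by $T^*$ form a spanning tree $T$ of $H'$. Choose a vertex $z$ such that every component of $T-z$ has at most $k/2$ marked points. Together these components have at least $k-1\ge k/2$ marked points. So there are edges $e_1,\dots,e_t$ of $T$, consecutive in $T$ around $z$, whose components together have between $k/4$ and $k/2$ marked points: either one component has at least $k/4$ of them, or we add components until this number is reached. Draw a short curve around $z$ from the face just before $e_1$ to the face just after $e_t$, and close it by the path of $T^*$ between these faces. The resulting simple closed curve $\zeta$ crosses $T$ exactly in $e_1,\dots,e_t$, once each. So it has at most $3k/4$ marked points on each side.

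We may regard $\zeta$ as a curve in the interior of $B$. Join the bottom to $\zeta$ by following $T^*$ from the root until we first meet $\zeta$. Double this path and open $\zeta$ between the two copies. This gives a curve with both ends on the bottom that separates the marked points as $\zeta$ does. Finally, reroute its right end close along the bottom and the right wall to the top. The result is a divider composed of a bounded number of portions, each following a path of $T^*$, the short curve around $z$, or the boundary of $B$. Every portion crosses each edge of $H$ at most twice and has $O(|\Gamma|)$ crossings with $\Gamma$.
\end{proof}

Now consider a simple drawing of $G$. Enclose it in a box $B_0$ whose marked points are the vertices, and let $\Gamma_{B_0}$ be the family of all edges. Subdividing the edges at the crossings and adding $O(n)$ connecting curves gives a scaffold $H$ with $O(n^4)$ edges.

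Suppose that we have constructed a box $B$ with $k_B\ge2$ marked points and a simple family $\Gamma_B$ of links and rays in $B$. Apply Lemma~\ref{lem_divider} with the scaffold $H\cap B$, and add the divider to $H$. The divider cuts $B$ into two {\em children}, and it cuts the arcs of $\Gamma_B$ into $O(|\Gamma_B|)$ {\em pieces}. The pieces in a child $B'$ form a simple family with the scaffold $H\cap B'$. Let $\Ch_{B'}$ consist of those that are chords. Let $\Gamma_{B'}$ contain one of the remaining pieces from each homotopy class. We continue until every box has a single marked point.

We obtain a binary tree of boxes in which a box at depth $j$ has at most $(3/4)^jn$ marked points. Its depth is $O(\log n)$, and every level multiplies the number of edges of $H$ by at most a constant. So the final graph $H$ has $n^{O(1)}$ edges.

The $n-1$ dividers are disjoint curves from the bottom to the top of $B_0$. After applying a homeomorphism, we may thus assume that $B_0=[\frac12,n+\frac12]\times[-1,1]$, that the vertices are the points $(i,0)$, $i\in[n]$, and that the dividers are the vertical segments $\{i+\frac12\}\times[-1,1]$. We call these segments {\em rulings}. Every box of the hierarchy is now {\em standard}, that is, of the form $[a-\frac12,b+\frac12]\times[-1,1]$ with the marked points $(a,0),\dots,(b,0)$.

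We are going to count the possible sets $[\Gamma_B]$ from the leaves of the tree to the root.

\subsection{Counting compatible sets of rays}

\begin{lemma}\label{lem_rays}
Let $\Gamma$ be a simple family of rays ending on the same wall of a box with $k$ marked points. Then $[\Gamma]$ has at most $k$ classes with a given source, and at most $2^{O(\varphi(d,k))}$ compatible subsets of size at most $d$.
\end{lemma}

\begin{proof}
Replace $\Gamma$ by representatives of its classes as in Proposition~\ref{prop_top}(a). The rays with a common source $u$ are still noncrossing. Order them from bottom to top along the wall. Two consecutive rays bound, together with a part of the wall, a triangle. This triangle has a marked point in its interior, since the rays are not homotopic. Choose one such point $w$ and call it the {\em witness\/} of the lower ray. The triangles at $u$ have disjoint interiors, so the pair $(u,w)$ identifies the ray. This proves the first statement.

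The topmost ray at each source has no witness. At most $d$ of these at most $k$ rays can be chosen in $2^{O(\varphi(d,k))}$ ways. We identify the other rays with their pairs $(u,w)$ and join two of them in a graph $K$ if they cross. By Lemma~\ref{lem_indep}, it remains to show that $K$ is crossing-like.

Let $U,W$ be disjoint sets of marked points, and let $R\subseteq U\times W$ be a set of rays in which any two crossing rays have a common source or a common witness. We show that $|R|\le10(|U|+|W|)$. Call the components of $K[R]$ {\em clusters}. Rays with a common source do not cross. Hence all rays in a cluster have the same witness, and so they have distinct sources.

Suppose that the clusters of size at least three contain $N_1$ rays in total. The union of the rays of a cluster, with the sources removed, is a connected set, and these sets are pairwise disjoint. So the bipartite incidence graph between $U$ and these clusters is planar. It is a simple graph with $N_1$ edges and at most $|U|+N_1/3$ vertices. Thus $N_1\le2(|U|+N_1/3)$, that is, $N_1\le6|U|$.

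Let $N_2$ be the number of remaining clusters, and suppose that $N_2\ge2$. Choose one ray from each and contract the wall to a point. We get a connected bipartite plane multigraph with $N_2$ edges and at most $|U|+1$ vertices, and hence with at least $N_2-|U|+1$ faces. A bounded face of length two is a triangle between two rays with a common source, so it contains the witness of the lower ray. Thus at most $|W|+1$ faces have length two, and the others have length at least four. This gives
$$2N_2\ge4(N_2-|U|+1)-2(|W|+1),$$
so $N_2\le2|U|+|W|$. The last inequality clearly holds for $N_2\le1$ as well. Altogether, $|R|\le N_1+2N_2\le10|U|+2|W|$.
\end{proof}

\subsection{Counting families of chords}

Let $\Ch$ be a simple family of chords in a box with $k$ marked points. A {\em comb\/} for $\Ch$ consists of $k$ disjoint simple curves, the {\em teeth}, that join the bottom to the marked points so that every tooth crosses every chord at most once. We number the teeth from left to right along the bottom. For a chord $\gamma$, let $A(\gamma)\subseteq[k]$ be the set of teeth crossing $\gamma$. These teeth lead exactly to the marked points that $\gamma$ separates from the bottom, so $A(\gamma)$ depends only on the class of $\gamma$.

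\begin{lemma}\label{lem_comb}
For every scaffold $H$ for $\Ch$, there is a comb whose teeth cross every edge of $H$ at most once each. For every comb, the family $\{A(\gamma);\,\gamma\in\Ch\}$ is strongly separated, and the class of $\gamma$ is determined by the comb, by $A(\gamma)$ and by the number of ends of $\gamma$ on the left wall.
\end{lemma}

\begin{proof}
Take a shortest path tree in the graph of adjacent inner faces of $H$, rooted at a face adjacent to the bottom, where the length of a path is its number of crossings with $\Ch$. Suppose that a shortest path crosses a chord $\gamma$ at a point $x$, and the next time at a point $y$. Every chord crossing $\gamma$ between $x$ and $y$ also crosses the path between $x$ and $y$, since it crosses the closed curve formed by these two portions an even number of times. So walking along $\gamma$ instead would save at least two crossings, a contradiction. Now attach the root to the bottom and every marked point, as a leaf, to an incident face. The paths from the bottom to the marked points can be pulled apart in a thin neighborhood of the tree. They form the required comb.

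Let $\gamma,\gamma'\in\Ch$, and let $D$ be the region of the complement of $\gamma\cup\gamma'$ that contains the bottom. As the chords cross at most once, $D$ is a disc whose boundary meets each of them in at most one subarc. The teeth in $A(\gamma)\setminus A(\gamma')$ leave $D$ through $\gamma$, and those in $A(\gamma')\setminus A(\gamma)$ leave it through $\gamma'$. Since the teeth are disjoint, one group precedes the other along the bottom.

Finally, orient $\gamma$ so that the bottom is on its right. Then $\gamma$ crosses the teeth of $A(\gamma)$ in increasing order, each from left to right, and it starts on the left wall unless both its ends are on the right wall. This information determines the class, because the complement of the comb in the box is simply connected.
\end{proof}

\begin{corollary}\label{cor_chords}
The set $[\Ch]$ has at most $2^{O(\varphi(d,k))}$ compatible subsets of size at most $d$.
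\end{corollary}

\begin{proof}
Fix a comb. Two disjoint chords separate nested or disjoint regions from the bottom. So a compatible set of classes gives a laminar family of sets $A(\gamma)$, and each set comes from at most three classes. Apply Lemma~\ref{lem_laminar}.
\end{proof}

\begin{lemma}\label{lem_count_chords}
Let $B$ be a standard box with $k$ marked points and let $M\ge k$. Consider all simple families $\Ch$ of at most $M$ chords in $B$ that have a scaffold with at most $L$ edges containing the rulings in $B$. Then $[\Ch]$ takes at most $2^{O(M^{2/3}k^{2/3}+k\log L)}$ values.
\end{lemma}

\begin{proof}
We may assume that $L\ge k$. By Lemma~\ref{lem_comb}, the family $\Ch$ has a comb with at most $kL$ crossings with the rulings. We count such combs using normal coordinates, up to isotopies of $B$ that fix the marked points and the walls. These isotopies do not change the classes of chords.

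Deform the comb so that it has as few crossings with the rulings as possible. The rulings cut $B$ into $k$ rectangles, each with one marked point. By minimality, no portion of the comb in a rectangle forms a bigon without a marked point with a ruling. There are only $O(1)$ isotopy types of other portions in a rectangle, and a system of disjoint portions is determined up to isotopy by the number of portions of each type. The systems in neighboring rectangles can be joined in only one way. So there are at most $(kL)^{O(k)}=2^{O(k\log L)}$ combs.

Given the comb, Lemma~\ref{lem_comb} shows that $[\Ch]$ is determined by three strongly separated families of at most $M$ sets, one for each number of ends on the left wall. Apply Theorem~\ref{thm_ss}.
\end{proof}

\subsection{Gluing two boxes}

\begin{lemma}\label{lem_glue}
Let a divider $\sigma$ cut a box $B$ with $k$ marked points into boxes $B_1$ and $B_2$. For $j=1,2$, let $\A_j$ be a set of classes of arcs in $B_j$. Consider all simple families $\Gamma$ of links and rays in $B$, in general position with respect to $\sigma$, that are cut by $\sigma$ into at most $M$ pieces so that the set of classes of the pieces in $B_j$ is exactly $\A_j$. Then $[\Gamma]$ takes at most $2^{O(\varphi(M,k^2)+k)}$ values.
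\end{lemma}

\begin{proof}
We may assume that some such $\Gamma$ exists, so each $\A_j$ is the set of classes of a simple family. Assign every arc of $\Gamma$ to one of its marked ends. The arcs assigned to a marked point $v$ form a noncrossing family $\Gamma_v$. Let $d_v$ be its number of pieces. The numbers $d_v$ can be chosen in at most $2^{M+k}$ ways. For every $v$ and $j$ we record the following data.
\begin{enumerate}
\item[(1)] The set of classes of the pieces of $\Gamma_v$ in $B_j$.
\item[(2)] The number of pieces in each of these classes.
\item[(3)] For each crossing of $\Gamma_v$ with $\sigma$, from bottom to top, whether the piece in $B_j$ starting there returns to $\sigma$ higher, lower or not at all, and whether it is trivial.
\end{enumerate}

The set in (1) is a compatible subset of $\A_j$ of size at most $d_v$. Its links all end at $v$, and $\A_j$ has fewer than $k$ such links. Its rays are counted by Lemma~\ref{lem_rays}, applied to each wall, and its chords by Corollary~\ref{cor_chords}. Hence there are $2^{O(\varphi(d_v,k))}$ choices for (1). There are $2^{O(d_v)}$ choices for (2) and (3). By~\eqref{eq_sum}, the total number of choices is $2^{O(\varphi(M,k^2)+k)}$.

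It remains to check that the data determine $[\Gamma_v]$. A piece with no end on $\sigma$ is a whole arc, and its class is given by (1). Orient the other nontrivial pieces in $B_j$ away from $\sigma$, taking both orientations if both ends lie on $\sigma$. The multiset of the resulting oriented classes is given by (1) and (2), and their order along $\sigma$ is given by Proposition~\ref{prop_top}(b). By (3) we know the positions of the ends of the trivial pieces. So for every crossing with $\sigma$, we know the oriented classes of the two pieces starting there. The pieces in $B_j$ with both ends on $\sigma$ are disjoint, so their ends are matched like parentheses, and (3) determines this matching. We can therefore trace every arc of $\Gamma_v$ and list the oriented classes of its pieces in order. This list determines the class of the arc in $B$, since $\sigma$ is a simple curve avoiding the marked points.
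\end{proof}

\subsection{Counting weak isomorphism classes}

Apply the construction from Subsection~\ref{sub_construction} to every simple drawing of $G$. There are $2^{O(n\log n)}$ possibilities for the left-to-right order of the vertices and for the tree of standard boxes. We fix both.

For a box $B$ of the tree, let $m_B$ be the sum of the degrees in $G$ of its $k_B$ marked points, and let $M_B=\min(m_B,3k_B^2)$. Then $M_B\ge k_B$. Moreover, $|\Gamma_B|\le M_B$. Indeed, the arcs of $\Gamma_B$ contain distinct ends of edges of $G$, and $\Gamma_B$ has at most $\binom{k_B}2$ links and, by Lemma~\ref{lem_rays}, at most $2k_B^2$ rays.

A leaf box has only two classes of rays and no links. So there are at most $4^n$ choices for the sets $[\Gamma_B]$ at all the leaves. Let $B$ be a box with children $B_1,B_2$, and suppose that $[\Gamma_{B_1}]$ and $[\Gamma_{B_2}]$ are known. The family $\Gamma_B$ has $O(M_B)$ pieces. By Lemma~\ref{lem_count_chords} with $L=n^{O(1)}$, there are
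$$2^{O(M_B^{2/3}k_B^{2/3}+k_B\log n)}$$
choices for $[\Ch_{B_1}]$ and $[\Ch_{B_2}]$. Once these are chosen, Lemma~\ref{lem_glue} with $\A_j=[\Gamma_{B_j}]\cup[\Ch_{B_j}]$ leaves $2^{O(\varphi(M_B,k_B^2))}$ choices for $[\Gamma_B]$. Since $M_B\le3k_B^2$, we have
$$\varphi(M_B,k_B^2)=O\bigl(M_B(k_B^2/M_B)^{1/3}\bigr)=O\bigl(M_B^{2/3}k_B^{2/3}\bigr).$$

The boxes at depth $j$ have disjoint sets of marked points, each of size at most $(3/4)^jn$. Summing over these boxes and using H\"older's inequality, we get
$$\sum_BM_B^{2/3}k_B^{2/3}\le\Bigl(\sum_Bm_B\Bigr)^{2/3}\Bigl(\sum_Bk_B^2\Bigr)^{1/3}\le(2m)^{2/3}n^{2/3}(3/4)^{j/3}.$$
The sum of these bounds over all $j$ is $O(m^{2/3}n^{2/3})$. The terms $k_B\log n$ contribute $O(n\log^2n)$ in total, which is also $O(m^{2/3}n^{2/3})$, as $m\ge n/2$.

So there are $2^{O(m^{2/3}n^{2/3})}$ possibilities for the order of the vertices together with $[\Gamma_{B_0}]$. These data give the class of every edge of $G$, because a link is identified by its ends. By Proposition~\ref{prop_top}(c), they give the parity of the number of crossings of any two independent edges. In a simple drawing this number is $0$ or $1$, and adjacent edges do not cross. Hence the weak isomorphism class is determined. \qed


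\section{The lower bound in Theorem~\ref{thm_main}}\label{sec_lower}

As in~\cite{FPS24,PT06}, we start with many incidences between points and lines and resolve each of them in one of two ways. Let
$$a=\bigl\lfloor(n^2/m)^{1/3}\bigr\rfloor\qquad\text{and}\qquad b=\bigl\lfloor(m^2/n)^{1/3}/8\bigr\rfloor.$$
Both numbers are positive when $n$ is large. For every $(x,y)\in[a]\times[2ab]$, draw a {\em short\/} vertical edge from $(x,y)$ to $(x,y+\frac12)$. For every $(i,j)\in[b]\times[ab]$, draw a {\em long\/} edge as the graph of the function
$$x\mapsto ix+j+g_{ij}(x),\qquad0\le x\le a+1.$$
Here $g_{ij}$ is linear between consecutive integers, vanishes at $0$ and $a+1$, and takes a value $\pm\frac1{10}$ at every $x\in[a]$. The vertices are the ends of these edges. The underlying graph $G$ does not depend on the signs. It has at most $4a^2b+4ab\le8a^2b\le n$ vertices and $2a^2b+ab^2\le n/4+m/64\le m$ edges.

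Two long edges with the same $i$ are disjoint. For two long edges with different $i$, the difference of the two functions is strictly monotone. So the drawing is simple, after a small perturbation removing multiple crossings. The long edge $(i,j)$ crosses the short edge at $(x,ix+j)$ if and only if $g_{ij}(x)>0$. Different choices of the $a^2b^2$ signs thus give weakly nonisomorphic drawings, and
$$\Tw(G)\ge2^{a^2b^2}=2^{\Omega(m^{2/3}n^{2/3})}.$$
This completes the proof of Theorem~\ref{thm_main}. \qed


\section{Concluding remarks and open problems}

Theorem~\ref{thm_main} determines the order of the maximum of $\log\Tw(G)$ over graphs with at most $n$ vertices and $m$ edges. The maximum order is attained by all dense graphs and by matchings, but not by all graphs: a star has only one weak isomorphism class of simple drawings.

\begin{problem}
Does every regular graph $G$ with $n$ vertices and $m\ge n/2$ edges, for large $n$, satisfy $\Tw(G)\ge2^{\Omega(m^{2/3}n^{2/3})}$?
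\end{problem}

We have not tried to optimize the constants, and those given by our proof are large.

\begin{problem}
Does $n^{-2}\log\Tw(K_n)$ converge, and if so, to what limit?
\end{problem}

Kyn\v cl~\cite{K13} proved the bound $2^{n^2\alpha(n)^{O(1)}}$ also for {\em good abstract rotation systems}, which are only required to be realizable by a simple drawing on every four vertices. He asked whether their number is $2^{O(n^2)}$. Our argument needs an actual drawing in which to find the dividers, so it does not answer this question.

\end{document}
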